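\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Minimax drift estimation under fractional noise]{Minimax drift estimation for stochastic differential equations driven by fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the minimax rate for estimating the drift of a $d$-dimensional stochastic differential equation with additive fractional noise, from one trajectory sampled at high frequency on $[0,T]$. For every H\"older smoothness $\beta\ge1$ and every Hurst index $H\in(0,1)$, the rate in local $L^2$ loss is $T^{-\beta/(2\beta+d-2+1/H)}+T^{H-1}$. It is attained by the solution of an explicit linear system. The Hurst index is first estimated from second-order quadratic variations, and is then used to tune a filter that makes the noise independent of the past of the trajectory.
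\end{abstract}

\maketitle

\section{Introduction}

This paper concerns nonparametric inference for dynamical systems perturbed by noise with memory. The state evolves in $\R^d$ according to
\begin{equation}\label{model}
dX_t=b(X_t)\,dt+\sigma\,dW_t,\qquad X_0=x_0,
\end{equation}
where $W$ is a fractional Brownian motion (fBm) with independent coordinates and Hurst index $H\in(0,1)$, and $\sigma>0$. One trajectory is recorded with mesh $\Delta$ on $[0,T]$. We ask how well the function $b$ can be estimated as $T\to\infty$, when $H$ and $\sigma$ are also unknown.

For $H=1/2$ the answer is classical. A drift of smoothness $\beta$ can be estimated at the regression rate $T^{-\beta/(2\beta+d)}$ and no faster; see \cite{Hoffmann,Dalalyan,Strauch,NicklRay}.

For $H\ne1/2$ much is known about parametric models; see \cite{TudorViens,HNZ,PTV} and the recent account \cite{ABP}. The nonparametric theory is far less complete. Saussereau \cite{Saussereau} proved consistency of a kernel estimator in dimension one. The closest work is that of Comte and Marie, who obtained upper bounds for $d=1$ and $H>1/2$, from one long path \cite{CM1} and from independent copies \cite{CM2}. Their estimators are built on Skorokhod integrals, whose values depend on the unknown drift. A fixed-point remedy in a parametric setting is given in \cite{Marie}, and rates for the stationary density in \cite{ANPS}. We know of no $H\neq1/2$ for which the minimax rate for $b$ had been identified. The main obstacle is that the next noise increment is correlated with the current position, so a regression of increments on positions is biased.

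We show that for all $d\ge1$, $\beta\ge1$ and $H\in(0,1)$ the minimax rate is
\begin{equation}\label{rate}
\psi_T:=T^{-\beta/(2\beta+d-2+1/H)}+T^{H-1}.
\end{equation}
Theorem \ref{T:upper} gives a computable estimator that attains it, with no logarithmic loss. Theorem \ref{T:lower} shows that it cannot be improved, even with continuous observation. No contractivity of $b$ is assumed and no ergodic theorem is used.

A heuristic count explains the exponent. The path needs a time $\tau=h^{1/H}$ to cross a cube of side $h$. Each crossing reveals the drift with an error $\tau^{H-1}$, and there are about $Th^d/\tau$ crossings. Balancing the variance $\tau^{2H-1}/(Th^d)$ with the squared bias $h^{2\beta}$ gives the first term of \eqref{rate}. The second is the cost of estimating an additive constant. It also occurs in regression with long-memory errors and independent design \cite{Yang}, but there the first term does not depend on $H$.

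Our estimator of $H$ comes from the work of Bourguin, Gailus and Spiliopoulos \cite{BGS} on parametric slow-fast systems with small noise. They filter the observations so that the drift drops out and the data can be treated as an ideal Gaussian sample. A ratio of quadratic variations then gives $H$ with no knowledge of the drift or of the noise level, and the drift is fitted separately by a contrast adapted to the law of the noise. We carry their estimator of $H$ over to an unknown drift function on a long time interval. Our drift estimator rests on a second filter, tuned by the output of the first:
\[
F_H:=\mathrm{Id}+\cot(\pi H)\,\cH,
\]
where $\cH$ is the Hilbert transform in time. It turns the fractional noise into one that depends only on future innovations, which removes the bias. Since $\cH$ is skew-symmetric, it also leaves the least-squares quadratic form unchanged. The underlying relation between left and right fractional integrals is classical \cite[\S11]{SKM}, and the use we make of it is akin to forward filtering in econometrics \cite{HayashiSims}.

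We take $\beta$ as known, and we have not optimized the condition on $\Delta$.

Section \ref{S:cond} lists the conditions and two facts about the solution. Section \ref{S:H} treats the Hurst index. Section \ref{S:upper} constructs and analyzes the drift estimator, and Section \ref{S:lower} proves the lower bound. Standard tools are collected in Appendices \ref{A:aux} and \ref{A:gir}.

\section{Conditions and preliminary results}\label{S:cond}

Fix $\beta\ge1$ and $L\ge2$, and put $p:=\lceil\beta\rceil-1$.

\begin{condition}\label{C:drift}
The drift belongs to the class $\cB$ of maps $b:\R^d\to\R^d$ such that
\begin{itemize}
\item[-] $b$ is $L$-Lipschitz, $|b(0)|\le L$, and $x\cdot b(x)\le L-|x|^2/L$ for all $x$;
\item[-] the partial derivatives of orders $1,\dots,p$ are bounded by $L$, and those of order $p$ are $(\beta-p)$-H\"older with constant $L$.
\end{itemize}
\end{condition}

\begin{condition}\label{C:mesh}
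The data are $X_{k\Delta}$, $0\le k\le n:=T/\Delta$. Here $T\to\infty$ through the integers, $\Delta$ is a power of $2$, and $\Delta\le T^{-\kappa}$ for a fixed $\kappa>1/H$.
\end{condition}

Constants, including those implied by $\lesssim$ and $\asymp$, never depend on $T$, $\Delta$ or $b$. The symbol $O_P$ and the phrase \emph{with high probability} (probability tending to one) are meant uniformly in $b\in\cB$. We write $\ell:=\log T$ and $\br{x}:=1+|x|$. The volume of a set $A$ is $|A|$, the diameter of $Z(I)$ is $\osc_IZ$, and $\|\cdot\|_R$ is the $L^2$ norm on the ball $\{|x|\le R\}$.

Set $\gamma:=H-1/2$. We realize $W$ on the whole line as in \cite{MVN},
\begin{equation}\label{mvn}
W_t=c_H\int_\R\big[(t-u)_+^\gamma-(-u)_+^\gamma\big]\,dB_u,
\end{equation}
and let $\cF_t$ be generated by the increments of the Brownian motion $B$ before time $t$.

\begin{lemma}\label{L:moments}
Assume Condition \ref{C:drift}. There is $c>0$ such that $E\exp(c\sup_{[t,t+1]}|X|^2)\lesssim1$ for all $t\geq0$. For each $q\ge1$, one has $\|\osc_{[t,t+u]}X\|_{L^q}\lesssim u^H$ for all $t\ge0$ and $u\le1$.
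\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:moments}]
Let $U_t:=\sigma e^{-t}W_t+\sigma\int_0^te^{-(t-s)}(W_t-W_s)\,ds$, so that $dU=-U\,dt+\sigma\,dW$. This Gaussian process has bounded variance, and its suprema over unit intervals have uniformly Gaussian tails. The difference $Y:=X-U$ solves $Y'=b(Y+U)+U$, whence
\[
(|Y|^2)'\le C(1+|U|^2)-|Y|^2/L.
\]
Gronwall's and Jensen's inequalities give the first claim. The second follows from \eqref{model}.
\end{proof}

The next lemma replaces the Markov property. Let $t_*$ be a power of $2$ with $e^{2Lt_*}\le11/10$, and put $a(v):=c_H\big(v_+^{H+1/2}-(v-1)_+^{H+1/2}\big)/(H+1/2)$.

\begin{lemma}\label{L:density}
Assume Condition \ref{C:drift}. Let $s\ge0$, $0<u\le t_*$ and $\zeta:=u^{-1/2}(B_{s+u}-B_s)$. There is a $\sigma$-field $\cG$ independent of $\zeta$, with $\cF_s\subset\cG\subset\cF_{s+2u}$, such that on $[s,s+2u]$
\[
W_t=W_t^\circ+u^Ha\big(\tfrac{t-s}{u}\big)\zeta,\qquad X_t=\Psi_t(\zeta),
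\]
where $W^\circ$ and the maps $\Psi_t$ are $\cG$-measurable. For $t\in[s+u,s+2u]$, the map $\Psi_t$ is a bijection with $|\Psi_t(y)-\Psi_t(y')|\asymp u^H|y-y'|$. Moreover, the conditional density $\pi_t(y)$ of $X_t$ given $\cG$ equals
\begin{equation}\label{dens}
(\sigma u^Ha(1))^{-d}\exp\big(-|\Psi_t^{-1}(y)|^2/2\big)
\end{equation}
up to a factor between two positive constants that depend only on $d$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:density}]
Let $\cG$ be generated by the increments, before time $s+2u$, of the process $B_t-u^{-1/2}((t-s)_+\wedge u)\zeta$. The decomposition of $W$ follows from \eqref{mvn}. Let $\Psi_t(y)$ be the solution started from $X_s$ with $\zeta$ replaced by $y$. By Gronwall's inequality,
\[
\big|\Psi_t(y)-\Psi_t(y')-\sigma u^Ha\big(\tfrac{t-s}{u}\big)(y-y')\big|\le(e^{2Lu}-1)\,\sigma u^H\,|y-y'|\max_{[0,2]}a .
\]
Now $\max_{[0,2]}a\le\frac52\min_{[1,2]}a$. Hence $\Psi_t$ is $\sigma u^Ha(\frac{t-s}u)$ times the sum of the identity and a $\frac14$-Lipschitz map. A change of variables completes the proof.
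\end{proof}

We shall use two consequences. Taking $u=v/2$ gives
\begin{equation}\label{short}
P(X_{s+v}\in A\mid\cF_s)\lesssim|A|\,v^{-Hd},\qquad0<v\le2t_*.
\end{equation}
Next take $s=jt_*$ and $u=t_*$. Write $\cG_j,\zeta_j$ for the resulting objects, and set $K_j:=[(j+1)t_*,(j+2)t_*)$. The variables $\Gamma_j:=1+\sup_{t\in K_j}|\Psi_t(0)|$ satisfy $\Gamma_j\lesssim1+\sup_{K_j}|X|+|\zeta_j|$, so they are bounded in every $L^q$. By \eqref{dens},
\begin{equation}\label{long}
e^{-C(|y|+\Gamma_j)^2}\lesssim\pi_t(y)\lesssim1\wedge\big(\Gamma_j/\br{y}\big)^{d+3},\qquad t\in K_j.
\end{equation}

\section{Estimation of the Hurst index}\label{S:H}

For a path $Z$, let $V_\Delta(Z):=\sum_{k=2}^{T/\Delta}|Z_{k\Delta}-2Z_{(k-1)\Delta}+Z_{(k-2)\Delta}|^2$. We use the estimator
\[
\hat H:=\frac12-\frac1{2\log2}\log\frac{V_\Delta(X)}{V_{2\Delta}(X)}
\]
of \cite[Section 3]{BGS}, which has its roots in \cite{IstasLang,Coeurjolly,KS}. Their comparison with the driftless model extends to a growing horizon, uniformly over $\cB$.

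\begin{theorem}\label{T:H}
Under Conditions \ref{C:drift} and \ref{C:mesh}, $\hat H-H=O_P(n^{-1/2}+\Delta)=O_P(1/T)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:H}]
Second differences of fBm have correlations $O(|j|^{2H-4})$ at lag $j$, and these are square summable. By Chebyshev's inequality,
\[
V_\Delta(\sigma W)=d\sigma^2(4-4^H)\,n\Delta^{2H}\big(1+O_P(n^{-1/2})\big).
\]
A second difference of $X-\sigma W$ has the form $\int_t^{t+\Delta}(b(X_u)-b(X_{u-\Delta}))\,du$. Lemma \ref{L:moments} therefore gives $EV_\Delta(X-\sigma W)\lesssim n\Delta^{2+2H}$. Since $V_\Delta^{1/2}$ is a seminorm, $V_\Delta(X)=V_\Delta(\sigma W)(1+O_P(\Delta))$. The same holds for the mesh $2\Delta$, and we take the ratio.
\end{proof}

\section{A filtered least-squares estimator for the drift}\label{S:upper}

\subsection{The filter}

The Hilbert transform $\cH f(t)=\frac1\pi\,\mathrm{p.v.}\int f(u)(t-u)^{-1}du$ has symbol $-\mathrm i\operatorname{sgn}\lambda$. Thus, with $\br{\cdot,\cdot}$ and $\|\cdot\|$ referring to real $L^2(\R)$,
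\begin{equation}\label{skew}
\br{f,F_Hf}=\|f\|^2,\qquad\|F_Hf\|=\|f\|/\sin(\pi H).
\end{equation}
Given $\tau>0$, put $t_k:=k\tau$ and $I_k:=[t_k,t_{k+1})$. For a locally H\"older path $Z$ that grows at most like a power less than one, define
\[
J_k(Z):=\frac1\pi\,\mathrm{p.v.}\int_\R Z_u\Big(\frac1{t_{k+1}-u}-\frac1{t_k-u}\Big)du.
\]
If $Z$ is Lipschitz and $Z'$ has compact support, integration by parts gives $J_k(Z)=\int_{I_k}\cH Z'$. Fix a coordinate $i$, and define the filtered noise
\[
\varepsilon_k:=\sin(\pi H)\,(W^i_{t_{k+1}}-W^i_{t_k})+\cos(\pi H)\,J_k(W^i).
\]
Let $r(j):=\frac12(|j+1|^{2H}-2|j|^{2H}+|j-1|^{2H})$. This sequence is $O(\br{j}^{2H-2})$, and it is absolutely summable if $H\le1/2$.

\begin{lemma}\label{L:filter}
One has
\begin{equation}\label{future}
\varepsilon_k=c_H\int_{t_k}^\infty\big[(u-t_k)_+^\gamma-(u-t_{k+1})_+^\gamma\big]\,dB^i_u.
\end{equation}
Consequently, for finitely many bounded $\cF_{t_k}$-measurable variables $\varphi_k$,
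\begin{equation}\label{iso}
E\Big(\sum_k\varphi_k\varepsilon_k\Big)^2=\tau^{2H}\sum_{k,l}r(k-l)\,E[\varphi_k\varphi_l].
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:filter}]
The spectral form of \eqref{mvn} is
\[
W_t=c\int\frac{e^{\mathrm i\lambda t}-1}{\mathrm i\lambda}\,(\mathrm i\lambda)^{-\gamma}\,\hat B(d\lambda).
\]
The functional $J_k$ vanishes on constants and maps $e^{\mathrm i\lambda\cdot}$ to $-\mathrm i\operatorname{sgn}(\lambda)(e^{\mathrm i\lambda t_{k+1}}-e^{\mathrm i\lambda t_k})$. So $\varepsilon_k$ is obtained from the increment of $W^i$ by inserting the factor
\[
\sin(\pi H)-\mathrm i\operatorname{sgn}(\lambda)\cos(\pi H)=e^{\mathrm i\pi\gamma\operatorname{sgn}\lambda}.
\]
This factor turns $(\mathrm i\lambda)^{-\gamma}$ into $(-\mathrm i\lambda)^{-\gamma}$. That is, it reverses the kernel of \eqref{mvn} in time, which proves \eqref{future}.

The kernel in \eqref{future} vanishes before $t_k$. Hence $\sum_k\varphi_k\varepsilon_k$ is the It\^o integral of an adapted process, and its second moment is $\sum_{k,l}E[\varphi_k\varphi_l]E[\varepsilon_k\varepsilon_l]$. Finally $E[\varepsilon_k\varepsilon_l]=\tau^{2H}r(k-l)$, because the inserted factor has modulus one.
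\end{proof}

\begin{remark}
Formula \eqref{iso} is what one would get if the $\varphi_k$ were independent of the noise. It relies on tuning the filter to the true $H$. This is why we need an estimator of $H$ that requires no estimate of $b$.
\end{remark}

\subsection{The estimator and its rate}

Fix a constant $\delta\in(0,1]$. Let $h$ be the largest power of $2$ not exceeding $T^{-1/(2\beta+d-2+1/\hat H)}$, and $\tau$ the largest power of $2$ not exceeding $(\delta h)^{1/\hat H}$.

Split each unit cube $z+[0,1)^d$, $z\in\mathbb Z^d$, into equal cubes of side $1/\max(1,\lfloor e^{-|z|}/h\rfloor)$. The partition is thus coarser in regions that are seldom visited. A cube $Q$ of the partition has side $h_Q$, centre $x_Q$ and label $z_Q:=z$. For $0\le k<T/\tau$, let $Q_k$ be the cube containing $X_{t_k}$, and let $N_Q:=\tau\,\#\{k:Q_k=Q\}$.

Let $\mathcal V$ be the space of families $g=(g_Q)$, indexed by the cubes with $N_Q>0$, of real polynomials
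\[
g_Q(x)=\sum_{|\nu|\le p}g_{Q,\nu}\Big(\frac{x-x_Q}{h_Q}\Big)^\nu.
\]
We write $|g_Q|$ for the Euclidean norm of the coefficients, and $g_Q^*$ for the vector of coefficients with $\nu\ne0$. A bar over a path denotes its linear interpolation on the observation grid, extended by constants outside $[0,T]$. For $t\in I_k$ set
\[
g^\flat(t):=g_{Q_k}(X_{t_k}),\qquad g^\sharp(t):=g_{Q_k}(\bar X_t),
\]
and let both functions vanish outside $[0,T)$.

\begin{definition}\label{D:est}
The coordinate $\hat b^i$ is the piecewise polynomial given by the solution $\hat f\in\mathcal V$ of
\begin{equation}\label{system}
\mathcal A(\hat f,g)=\br{g^\flat,F_{\hat H}(\bar X^i)'}\quad\text{for all }g\in\mathcal V,
\end{equation}
where $\mathcal A(f,g):=\br{g^\flat,F_{\hat H}f^\sharp}+h^{-1}\sum_Qf_Q^*\cdot g_Q^*$. We set $\hat b=0$ on unvisited cubes. We set $\hat b=0$ everywhere if $\hat H\notin(0,1)$, if $\tau<\Delta$, or if \eqref{system} is singular.
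\end{definition}

\begin{theorem}[Upper bound]\label{T:upper}
Assume Conditions \ref{C:drift} and \ref{C:mesh}. There is $\delta_0>0$, depending only on $d$, $\beta$ and a compact subset of $(0,1)\times(0,\infty)$ containing $(H,\sigma)$, such that for every fixed $\delta\le\delta_0$ and $R>0$,
\[
\|\hat b-b\|_R^2+\frac\tau T\sum_k|\hat b(X_{t_k})-b(X_{t_k})|^2=O_P(\psi_T^2).
\]
\end{theorem}

\begin{remark}
The term $T^{H-1}$ in \eqref{rate} is at least as large as the other exactly when
\[
\beta(2H-1)\ge(1-H)(d-2+1/H).
\]
In that range the whole function is estimated at the same rate as a single additive constant.
\end{remark}

By Theorem \ref{T:H}, $(\hat H-H)\ell\to0$ in probability. With high probability, therefore, $(h,\tau)$ is one of at most four deterministic pairs, each satisfying
\[
h\asymp T^{-1/(2\beta+d-2+1/H)},\qquad\delta h/4\le\tau^H\le2\delta h.
\]
It suffices to treat each pair separately, so from now on $h$ and $\tau$ are deterministic. Note that
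\begin{equation}\label{scales}
Th^{2\beta}\asymp h^{-d}\tau^{2H-1}\asymp h^{2-d-1/H},\qquad\tau h^\beta\gtrsim1/T,\qquad Th^d\gtrsim1/h.
\end{equation}
By Lemma \ref{L:moments}, with high probability only cubes with $|z_Q|\le\ell^{2/3}$ are visited. We consider only these. They satisfy $h\le h_Q\asymp he^{|z_Q|}\le hT^{o(1)}$.

The proof follows the pattern of C\'ea's lemma for Galerkin schemes, in the norm
\[
\|g\|_{\mathcal V}^2:=\|g^\flat\|^2+h^{-1}\sum_Q|g_Q^*|^2.
\]
Lemma \ref{L:design} will give coercivity and Lemma \ref{L:noise} bounds the filtered noise. Lemma \ref{L:rem} accounts for the mesh, the finite horizon and the use of $\hat H$.

\begin{lemma}\label{L:design}
There is $C_0$, depending only on $d$, $\beta$ and the compact set of Theorem \ref{T:upper}, such that with high probability, for all $g\in\mathcal V$,
\begin{equation}\label{design}
\sum_QN_Q|g_Q|^2\le C_0\|g\|_{\mathcal V}^2,\qquad\|g^\sharp-g^\flat\|\le C_0\delta\|g\|_{\mathcal V}.
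\end{equation}
Moreover, for each $\eta>0$ there is $C_\eta$ such that for large $T$, with probability at least $1-\eta$, all cubes meeting $\{|x|\le R\}$ are visited and every visited cube satisfies
\begin{equation}\label{count}
e^{-C_\eta\br{z_Q}^2}\le\frac{N_Q}{T|Q|}\le C_\eta.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:design}]
Let $q:=2p+2$ and $w_k:=\tau^{-H}\osc_{I_k}X$. For $I_k\subset K_j$ let $w_k^\circ:=\tau^{-H}\osc_{I_k}W^\circ$, where $W^\circ$ is the process attached to $\cG_j$. Split each $K_j$ into equal dyadic intervals $J$ of length $\asymp\sqrt\tau$. Below, $C_1,C_2,\dots$ have the same dependence as $C_0$.

\emph{Step 1: good events.} Let $E_j\in\cG_j$ be the event on which
\begin{itemize}
\item[-] $|X_{jt_*}|\le\ell$, and $|W_t^\circ-W_{t'}^\circ|\le\ell|t-t'|^{H/2}$ on $[jt_*,(j+2)t_*]$;
\item[-] $w_k^\circ\le\ell$ for all $I_k\subset K_j$;
\item[-] $\tau\sum_{I_k\subset J}(1+w_k^\circ)^q\le C_1|J|$ for all $J\subset K_j$.
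\end{itemize}
With high probability $\max_j|\zeta_j|\lesssim\sqrt\ell$. The function $a$ is H\"older of order $1\wedge(H+\frac12)>H$, so in that case $w_k^\circ=\tau^{-H}\osc_{I_k}W+o(1)$ uniformly in $k$. We now use Lemma \ref{L:moments}, Gaussian tail bounds, and Lemma \ref{L:var} with self-similarity. For a suitable $C_1$, a union bound shows that with high probability all the $E_j$ occur, $w_k\le1+\sigma w_k^\circ$ for $t_k\ge t_*$, and $w_k\le\ell$ for all $k$. The initial interval $[0,t_*)$ then contributes at most $\ell^C$ to the sums below.

\emph{Step 2: the conditional density is comparable to a constant on $J\times Q$.} On $E_j$, the equation gives $|\Psi_t(\xi)-\Psi_{t'}(\xi)|\lesssim\ell|t-t'|^{H/2}$ for $|\xi|\le\ell$. Suppose that $|\Psi_t^{-1}(y)|\le\ell$ for some $(t,y)\in J\times Q$. Then for all $(t',y')\in J\times Q$,
\[
|\Psi_{t'}^{-1}(y')-\Psi_t^{-1}(y)|\lesssim h_Q+\ell\tau^{H/4}=o(1/\ell),
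\]
so \eqref{dens} varies by a factor of at most $2$ on $J\times Q$. If there is no such pair, \eqref{dens} is $O(e^{-\ell^2/2})$ on $J\times Q$. In both cases $\pi_{J,Q}:=\inf_{J\times Q}\pi_t(y)$ satisfies
\begin{equation}\label{flat}
\pi_{J,Q}\le\pi_t(y)\le C_2\pi_{J,Q}+T^{-2}\qquad\text{on }J\times Q.
\end{equation}

\emph{Step 3: concentration.} Put $m_Q:=|Q|\sum_J|J|\pi_{J,Q}$. Consider the variables
\[
\one_{E_j}\,\tau\sum_{I_k\subset K_j}\one_Q(X_{t_k})(1+w_k^\circ)^q,\qquad
\one_{E_j}\,\tau\sum_{I_k\subset K_j}\one_Q(X_{t_k})\,g_Q(X_{t_k})^2,
\]
where $g_Q$ runs through a $T^{-2}$-net of the unit sphere. They are $\cG_{j+2}$-measurable and at most $\ell^C$. Their conditional means given $\cG_j$ are controlled by \eqref{flat}, by the last property of $E_j$, and by $\int_Qg_Q^2\ge|Q|/C_3$.

Apply Lemma \ref{L:mart} with $x=\ell^2$, separately to even and odd $j$. There are polynomially many cubes and net points. So with high probability, for all $Q$ and all $g_Q$ with $|g_Q|=1$,
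\begin{equation}\label{two}
N_Q\le\tau\sum_{k:Q_k=Q}(1+w_k)^q\le C_4m_Q+\ell^C,\qquad
m_Q\le C_4\,\tau\sum_{k:Q_k=Q}g_Q(X_{t_k})^2+\ell^C.
\end{equation}
Taking $g_Q=1$ gives $m_Q\le C_4N_Q+\ell^C$.

\emph{Step 4: conclusion.} If $N_Q\ge1/h$, then \eqref{two} gives
\[
N_Q|g_Q|^2\le C_5\,\tau\sum_{k:Q_k=Q}g_Q(X_{t_k})^2 .
\]
If $N_Q<1/h$, use instead $|g_Q|^2\le C_5(g_Q(x)^2+|g_Q^*|^2)$ for $x\in Q$. This proves the first part of \eqref{design}. On $I_k$ we have $|g^\sharp-g^\flat|\le C_6\delta(1+w_k)^p|g_{Q_k}^*|$. Hence by \eqref{two},
\[
\|g^\sharp-g^\flat\|^2\le C_7\delta^2\sum_Q(N_Q+1/h)|g_Q^*|^2,
\]
which proves the second part.

By \eqref{long}, $m_Q\lesssim T|Q|$, and by \eqref{scales}, $T|Q|\gtrsim1/h$. This gives the upper bound in \eqref{count}. By Markov's inequality, with probability at least $1-\eta/2$, half of the $\Gamma_j$ are bounded by a constant depending on $\eta$. Then \eqref{long} and \eqref{two} give
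\[
N_Q\ge T|Q|e^{-C\br{z_Q}^2}-\ell^C.
\]
If $\br{z_Q}^2\le c\ell$ with $c$ small, the first term dominates. If $\br{z_Q}^2>c\ell$, the lower bound in \eqref{count} follows from $N_Q\ge\tau\gtrsim1/T$ once $C_\eta$ is large.
\end{proof}

\begin{lemma}\label{L:noise}
Let $M_{Q,\nu}:=\sum_{k:Q_k=Q}((X_{t_k}-x_Q)/h_Q)^\nu\varepsilon_k$. Then
\[
\sum_{Q:N_Q>0}\ \sum_{|\nu|\le p}M_{Q,\nu}^2/N_Q=O_P(T\psi_T^2).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:noise}]
For $y>0$ let $M_{Q,\nu}(y):=\sum_k\varphi_k\varepsilon_k$, where
\[
\varphi_k:=\one_Q(X_{t_k})\Big(\frac{X_{t_k}-x_Q}{h_Q}\Big)^\nu\,\one\big\{\tau\,\#\{l\le k:Q_l=Q\}\le y\big\}.
\]
These weights are adapted, $|\varphi_k|\le\one_Q(X_{t_k})$, and $\sum_k|\varphi_k|\le y/\tau$ on every path. If $H\le1/2$, then \eqref{iso} gives $EM_{Q,\nu}(y)^2\lesssim y\tau^{2H-1}$.

Let $H>1/2$, and split the pairs $k\le l$ in \eqref{iso} according to whether $t_l-t_k\le2t_*$. By \eqref{short}, the near pairs contribute at most a constant times
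\[
y\tau^{2H-1}\Big(1+\sum_{j\ge1}j^{2H-2}\min\big\{1,h_Q^d(j\tau)^{-Hd}\big\}\Big)\lesssim y\tau^{2H-1}(h_Q/h)^{2-1/H}.
\]
Here we used $2H-1<Hd$.

For a far pair, let $j(l)$ be the index with $t_l\in K_{j(l)}$. Then $\varphi_k$ is $\cG_{j(l)}$-measurable. By \eqref{long}, the far pairs contribute at most a constant times
\[
y\tau^{2H-1}|Q|\br{z_Q}^{-d-3}\,E\max_k\sum_l\br{l-k}^{2H-2}\Gamma_{j(l)}^{d+3}\lesssim y\,|Q|\br{z_Q}^{-d-3}T^{2H-1}.
\]
The last step is H\"older's inequality in $l$, with an exponent $s>1$ on the first factor such that $(2-2H)s<1$.

On the event \eqref{count}, $N_Q\in(y/2,y]$ for some $y$ in a deterministic set of $O(\br{z_Q}^2)$ powers of $2$. For that $y$ we have $M_{Q,\nu}^2/N_Q\le2M_{Q,\nu}(y)^2/y$. There are $O(h^{-d}e^{-d|z|})$ cubes with label $z$, of total volume one. The expectation of the sum in the lemma, restricted to that event, is therefore at most a constant times
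\[
h^{-d}\tau^{2H-1}\sum_z\br{z}^2e^{-(d-(2-1/H)_+)|z|}+T^{2H-1}\sum_z\br{z}^{-d-1}.
\]
Both series converge. By \eqref{scales}, the total is $O(T\psi_T^2)$.
\end{proof}

\begin{lemma}\label{L:rem}
Define $\rho_k$ by $\int_{I_k}F_{\hat H}(\bar W^i)'=\varepsilon_k/\sin(\pi H)+\rho_k$. Then $\sum_k\rho_k^2/\tau=O_P(T\psi_T^2)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:rem}]
Since $\bar W=W$ at the times $t_k$,
\[
\rho_k=\cot(\pi\hat H)\,J_k(\bar W^i-W^i)+\big(\cot(\pi\hat H)-\cot(\pi H)\big)J_k(W^i).
\]
The spectral representation gives $EJ_k(W^i)^2=\tau^{2H}$. By Theorem \ref{T:H}, the second term contributes $O_P(\tau^{2H-2}/T)=O_P(\tau^{2H-1})$.

Let $D(u)$ be the distance from $u\in\R$ to the observation grid. Then $\|\bar W_u-W_u\|_{L^2}\lesssim D(u)^H$, and Minkowski's inequality gives
\[
\|J_k(\bar W^i-W^i)\|_{L^2}\lesssim\int_\R\frac{\tau D(u)^H\,du}{|u-t_k||u-t_{k+1}|}\lesssim\Delta^H\log(1/\Delta)+\tau\big(t_{k+1}\wedge(T-t_k)\big)^{H-1}.
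\]
The two terms on the right come from $[0,T]$ and from its complement. So the first term of $\rho_k$ contributes
\[
O_P\big(T\tau^{-2}\Delta^{2H}\log^2(1/\Delta)+T^{2H-1}+\tau^{2H-1}+\ell\big).
\]
Condition \ref{C:mesh} gives $\Delta^H\log(1/\Delta)\lesssim1/T\lesssim\tau h^\beta$. By \eqref{scales}, all the contributions are $O_P(T\psi_T^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:upper}]
Choose $\delta_0$ so that $C_0\delta_0\le\frac14\sin(\pi H)$ throughout the compact set. By \eqref{skew} and \eqref{design}, with high probability, for all $g\in\mathcal V$,
\[
\mathcal A(g,g)=\|g\|_{\mathcal V}^2+\br{g^\flat,F_{\hat H}(g^\sharp-g^\flat)}\ge\tfrac12\|g\|_{\mathcal V}^2.
\]
In particular \eqref{system} has a unique solution. Let $f_Q$ be the Taylor polynomial of degree $p$ of $b^i$ at $x_Q$, and put $e:=\hat f-f$. Write $(\bar X^i)'=\tilde b+\sigma(\bar W^i)'$, where $\tilde b$ is the average of $b^i(X)$ over each sampling interval. Taking $g=e$ in \eqref{system},
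\begin{equation}\label{basic}
\tfrac12\|e\|_{\mathcal V}^2\le\br{e^\flat,F_{\hat H}(\tilde b-f^\sharp)}-\frac1h\sum_Qf_Q^*\cdot e_Q^*+\frac{\sigma}{\sin(\pi H)}\sum_{Q,\nu}e_{Q,\nu}M_{Q,\nu}+\sigma\sum_ke^\flat(t_k)\rho_k.
\end{equation}
Taylor's theorem and the Lipschitz property of $b$ give
\[
\|\tilde b-f^\sharp\|^2\lesssim\tau\sum_k(h_{Q_k}+\osc_{I_k}X)^{2\beta}+\Delta\sum_{k<n}\big(\osc_{[k\Delta,(k+1)\Delta]}X\big)^2=O_P(Th^{2\beta}).
\]
The last step uses $h_{Q_k}\lesssim h\exp|X_{t_k}|$ and Lemma \ref{L:moments}. Also $|f_Q^*|\lesssim h_Q$, so
\[
h^{-1}\sum_Q|f_Q^*|^2\le h^{1-d}T^{o(1)}\lesssim Th^{2\beta}
\]
by \eqref{scales} and $H<1$.

Now apply the Cauchy--Schwarz inequality to each term of \eqref{basic}. For the third term use \eqref{design} and Lemma \ref{L:noise}, and for the fourth use Lemma \ref{L:rem}. The result is $\|e\|_{\mathcal V}^2=O_P(T\psi_T^2)$.

This bounds $T^{-1}\|e^\flat\|^2$ by $O_P(\psi_T^2)$. By \eqref{design} and \eqref{count}, the same bound holds for $\|e\|_R^2$. Finally $|f_Q-b^i|\lesssim h_Q^\beta$ on $Q$, which contributes $O_P(h^{2\beta})$ to both losses.
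\end{proof}

\section{Optimality of the rate}\label{S:lower}

\begin{theorem}[Lower bound]\label{T:lower}
For every $H\in(0,1)$, $\sigma>0$ and $R>0$ there is $c>0$ such that
\[
\liminf_{T\to\infty}\ \inf_{\check b}\ \sup_{b\in\cB}P\big(\|\check b-b\|_R\ge c\,\psi_T\big)\ge\frac14.
\]
The infimum runs over all estimators that may use $H$, $\sigma$ and the whole path $(X_t)_{0\le t\le T}$.
\end{theorem}

In this section $h:=T^{-1/(2\beta+d-2+1/H)}$, $\tau:=h^{1/H}$ and $A:=\alpha h^\beta$. The number $\alpha\in(0,1]$ will be chosen small, and implied constants do not depend on it. We have
\begin{equation}\label{budget}
TA^2\tau^{1-2H}=\alpha^2h^{-d}.
\end{equation}
Choose an integer $m$ with $mH/2\ge\beta+1/H$, and a nonzero $\chi\in C_c^\infty((0,1)^d)$. Place $M\asymp h^{-d}$ disjoint cubes $x_j+(0,h)^d$ in the ball of radius $R$. For $\theta\in\{0,1\}^M$ let
\[
g_\theta(x):=A\sum_j\theta_j(\partial_1^m\chi)\Big(\frac{x-x_j}h\Big),\qquad b_\theta(x):=-x+g_\theta(x)\mathbf e_1,
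\]
where $\mathbf e_1$ is the first basis vector. For small $\alpha$, all the $b_\theta$ lie in $\cB$. Let $P_\theta$ be the law of $X$ under $b_\theta$, and let $\phi_t:=g_\theta(X_t)\one_{[0,T]}(t)$.

When $H<1/2$ we need the cancellations in time integrals of $\phi$. We obtain them by a conditioning argument familiar from regularization by noise \cite{CG,Le}.

\begin{lemma}\label{L:cancel}
Let $H<1/2$, $\mu:=h^{2\beta-3/2}\tau$ and $S(u):=A^2\min(u^2,u\tau)+\mu^2u^2$. For large $T$, every $\theta$ and every interval $I\subset[0,T]$, one has $E_\theta(\int_I\phi)^2\lesssim S(|I|)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:cancel}]
Let $u\le u_0:=\tau h^{-1/2}$. We have
\[
X_{t+u}=e^{-u}X_t+\sigma\int_t^{t+u}e^{-(t+u-s)}dW_s+O(Au).
\]
By \eqref{mvn}, the integral is conditionally Gaussian given $\cF_t$, with independent coordinates of standard deviation $\asymp u^H$. We integrate by parts $m$ times against its density, and use that $g_\theta$ is $O(A/h)$-Lipschitz. This gives
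\[
|E_\theta[g_\theta(X_{t+u})\mid\cF_t]|\lesssim A\min\{1,(\tau/u)^{mH}\}+\mu.
\]
At $u=u_0$ the right side is $O(\mu)$, by the choice of $m$.

Write $\phi=\phi^{(1)}+\phi^{(2)}$, where $\phi^{(1)}_s:=E_\theta[\phi_s\mid\cF_{s-u_0}]$ for $s\ge u_0$, and $\phi^{(1)}_s:=0$ otherwise. Then $|\phi^{(1)}|\lesssim\mu$. The moment $E_\theta[\phi^{(2)}_s\phi^{(2)}_{s+u}]$ vanishes for $u\ge u_0$, and is $O(A^2\min\{1,\tau^2/u^2\}+A\mu)$ for $u<u_0$. Since $\mu u_0=o(A\tau)$, integration gives
\[
E_\theta\Big(\int_I\phi\Big)^2\lesssim A^2\tau|I|+\mu^2|I|^2.
\]
For $|I|\le\tau$ use $|\phi|\lesssim A$ instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lower}]
We treat the two terms of $\psi_T$ separately, using the norm $\|\cdot\|_{\mathrm{CM}}$ and the laws $P^v$ of Appendix \ref{A:gir}.

The drifts $-x$ and $-x+\alpha T^{H-1}\mathbf e_1$ belong to $\cB$. By scaling, $\|\one_{[0,T]}\|_{\mathrm{CM}}^2=CT^{2-2H}$. The Kullback--Leibler divergence between the two laws is thus $O(\alpha^2)$, and the two-point bound \cite[Chapter 2]{Tsybakov} gives the term $T^{H-1}$.

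For the other term, the Varshamov--Gilbert lemma \cite[Chapter 2]{Tsybakov} provides a set $\Theta$ of at least $2^{M/8}$ indices whose drifts are at mutual distance $\gtrsim A$ in $\|\cdot\|_R$. By Fano's inequality, for any law $P_*$, every rule for recovering $\theta\in\Theta$ has maximal error probability at least
\[
1-\frac{\max_\theta\KL(P_\theta,P_*)+\log2}{\log\#\Theta}.
\]
It therefore suffices to find $P_*$ with
\begin{equation}\label{goal}
\max_\theta\KL(P_\theta,P_*)\lesssim(\alpha^2+o(1))h^{-d},
\end{equation}
and then to take $\alpha$ small.

\emph{The case $H\ge1/2$.} Take $P_*=P^0$. By \eqref{gir}, $\KL(P_\theta,P^0)\lesssim E_\theta\|\phi\|_{\mathrm{CM}}^2$. If $H=1/2$, this is $O(TA^2)$. If $H>1/2$, Lemma \ref{L:moments} gives
\[
E_\theta\int_\R|\phi_{t+u}-\phi_t|^2dt\lesssim TA^2\min\{1,(u/\tau)^{2H}\}+A^2(u\wedge T).
\]
Then \eqref{cm} yields $E_\theta\|\phi\|_{\mathrm{CM}}^2\lesssim TA^2\tau^{1-2H}$. In both cases \eqref{goal} follows from \eqref{budget}.

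\emph{The case $H<1/2$.} Here the Cameron--Martin norm gives a large weight to slow components of $\phi$. We absorb them into a mixture, in the spirit of \cite{YangBarron}. Divide $[0,T]$ into $N:=\lceil h^{1/2-d}\rceil$ blocks of length $\Lambda:=T/N\ge1$. Let $\mathcal U$ be the set of functions that are constant on each block, with values in $T^{-2}\mathbb Z\cap[-1,1]$. Let $P_*$ be the uniform mixture of the laws $P^v$, $v\in\mathcal U$. Note that $\log\#\mathcal U\lesssim N\ell=o(h^{-d})$.

Define a random element $\hat v\in\mathcal U$ as follows. It vanishes on the first block. On each later block it is the average of $\phi$ over the preceding block, rounded to $T^{-2}\mathbb Z$. Keeping a single term of the mixture gives
\[
\log\frac{dP_\theta}{dP_*}\le\log\#\mathcal U+\log\frac{dP_\theta}{dP^v}\Big|_{v=\hat v}.
\]
The process $\hat v$ is adapted. By locality of the It\^o integral on the events $\{\hat v=v\}$, the last term is given by \eqref{gir} with $\hat v$ in place of $v$, and its stochastic integral has mean zero. Hence
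\[
\KL(P_\theta,P_*)\le o(h^{-d})+CE_\theta\|\phi-\hat v\|_{\mathrm{CM}}^2.
\]

Extend $\hat v$ by zero. We claim that, for all $t\in\R$ and $u>0$,
\[
E_\theta\Big(\int_t^{t+u}(\phi-\hat v)\Big)^2\lesssim S(u\wedge\Lambda).
\]
For $u\le\Lambda$ this follows from Lemma \ref{L:cancel}, because $(u/\Lambda)^2S(\Lambda)\le S(u)$. For $u>\Lambda$ the block integrals telescope, leaving a bounded number of terms to which the same lemma applies. Rounding errors are covered by $S$, because $\mu\ge1/T$.

By \eqref{cm},
\[
E_\theta\|\phi-\hat v\|_{\mathrm{CM}}^2\lesssim\int_0^\infty(T+u)S(u\wedge\Lambda)\,u^{-2-2H}du\lesssim TA^2\tau^{1-2H}+T\mu^2\Lambda^{1-2H}.
\]
The first term is \eqref{budget}. The second is at most $T\mu^2\Lambda\asymp h^{1/2-d}$. This proves \eqref{goal}.
\end{proof}

\appendix

\section{Auxiliary results}\label{A:aux}

\begin{lemma}\label{L:mart}
Let $Y_j\in[0,K]$ be a finite adapted sequence, and let $y_j$ be the conditional mean of $Y_j$ given the preceding $\sigma$-field. With probability at least $1-2e^{-x}$,
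\[
\sum Y_j\le2\sum y_j+Kx\qquad\text{and}\qquad\sum y_j\le2\sum Y_j+2Kx.
\]
\end{lemma}

\begin{proof}
On $[0,1]$ we have $e^y\le1+2y$ and $e^{-y}\le1-y/2$. Hence $\exp(\sum(Y_j-2y_j)/K)$ and $\exp(\sum(y_j/2-Y_j)/K)$ are supermartingales, and Markov's inequality applies.
\end{proof}

\begin{lemma}\label{L:var}
Let $q\ge2$ and $G_N(f):=(N^{-1}\sum_{k=0}^{N-1}(\osc_{[k,k+1]}f)^q)^{1/q}$. There is $c>0$ such that
\[
P\big(G_N(W)>\|\osc_{[0,1]}W\|_{L^q}+1\big)\le\exp(-cN^{2(1-H)/q}).
\]
\end{lemma}

\begin{proof}
The functional $G_N$ is a seminorm, and $EG_N(W)\le\|\osc_{[0,1]}W\|_{L^q}$. Choose one subinterval of each $[k,k+1]$. The corresponding increments of $W$ have covariances $O(\br{k-l}^{2H-2})$, so their covariance matrix has norm $O(N^H)$. Thus every $f$ in the Cameron--Martin unit ball satisfies $\sum_k(\osc_{[k,k+1]}f)^2\lesssim N^H$, with each term at most one. It follows that $G_N(f)\lesssim N^{(H-1)/q}$. The Gaussian concentration inequality gives the claim.
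\end{proof}

\section{Preliminaries on the Girsanov formula}\label{A:gir}

We recall the following facts; see \cite{NO}. On $[0,T]$, a scalar fBm is a Volterra transform of a Brownian motion $\tilde B$ that generates the same filtration. For $f$ supported in $[0,T]$, let $\|f\|_{\mathrm{CM}}$ be the Cameron--Martin norm of $\int_0^\cdot f$. There is a linear operator $\mathcal D$, with $(\mathcal Df)_t$ depending only on $f|_{[0,t]}$, such that $\|f\|_{\mathrm{CM}}^2=\int_0^T(\mathcal Df)_t^2\,dt$. Adding $\int_0^\cdot f$ to the fBm amounts to adding $\int_0^\cdot\mathcal Df$ to $\tilde B$.

The spectral representation gives $\|f\|_{\mathrm{CM}}^2\lesssim\int|\hat f(\lambda)|^2|\lambda|^{2H-1}d\lambda$. By Plancherel's theorem,
\begin{equation}\label{cm}
\|f\|_{\mathrm{CM}}^2\lesssim
\begin{cases}
\displaystyle\int_0^\infty u^{-2H}\int_\R|f_{t+u}-f_t|^2\,dt\,du,&H>1/2,\\[3mm]
\displaystyle\int_0^\infty u^{-2-2H}\int_\R\Big(\int_t^{t+u}f\Big)^2dt\,du,&H<1/2.
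\end{cases}
\end{equation}

Let $v$ be a deterministic step function on $[0,T]$, taken constant if $H>1/2$. Let $P^v$ be the law of the solution with drift $-X_t+v_t\mathbf e_1$. With $\tilde B$ attached to $W^1$, Girsanov's theorem gives, $P_\theta$-almost surely,
\begin{equation}\label{gir}
\log\frac{dP_\theta}{dP^v}=\frac1\sigma\int_0^T\mathcal D(\phi-v)\,d\tilde B+\frac1{2\sigma^2}\|\phi-v\|_{\mathrm{CM}}^2.
\end{equation}
Novikov's condition holds for each fixed $T$. If $H\le1/2$, the norm in \eqref{gir} is bounded. If $H>1/2$, choose $H'<H$ and $s<1$ with $sH'>H-1/2$. Since $g_\theta$ is bounded and Lipschitz, \eqref{cm} bounds the squared norm by $C_T(1+\|X\|_{C^{H'}[0,T]}^{2s})$, and Fernique's theorem applies.

\end{document}
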